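\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\LR}{L(\mathbb R)}
\newcommand{\J}[1]{J_{#1}(\mathbb R)}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZFDC}{\mathsf{ZF}+\mathsf{DC}}
\newcommand{\leT}{\leqslant_{\mathsf T}}
\newcommand{\eqT}{\equiv_{\mathsf T}}
\newcommand{\eqH}{\equiv_{\mathsf h}}
\newcommand{\bS}[1]{\boldsymbol\Sigma^1_{#1}}
\newcommand{\bD}[1]{\boldsymbol\Delta^1_{#1}}
\newcommand{\rs}{{\upharpoonright}}
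\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\dom}{dom}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\SideTitle}[1]{\bigbreak\noindent\textbullet\enskip\textsc{#1}\par\nobreak\smallskip}

\begin{document}

\title{Weak Turing determinacy and $\AD$ in $\LR$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a function $f\colon 2^\omega\to2^\omega$ \emph{sparse} if distinct points of its graph have distinct Turing degrees. We prove in $\ZFDC$:

\smallskip
\centerline{\emph{$\AD$ holds in $\LR$ if and only if $\LR$ contains no sparse function.}}
\smallskip

\noindent Hence, in $\LR$, each of the following is equivalent to $\AD$:
\begin{itemize}
\item[--] Every cofinal set of Turing degrees contains some degree together with its jump.
\item[--] No cofinal set of Turing degrees has a choice function.
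\end{itemize}
This strengthens Woodin's theorem that Turing determinacy implies $\AD$ in $\LR$, and extends to all of $\LR$ a phenomenon found by Sami for $\Delta^1_1$ sets. The same equivalences hold for each class $\bD{2n}$, for the projective sets and, assuming Uniformization, for all sets. The sparse function is built directly from an undetermined game.
\end{abstract}

\maketitle

\section*{Introduction}

By a lemma of Martin \cite{Mar68}, a determined set of Turing degrees contains or omits a cone. It is an old question how much determinacy can be recovered from this consequence. Friedman \cite{Fri71} showed that Turing determinacy for Borel sets already needs uncountably many iterations of the power set. Harrington \cite{Har78} derived $0^\#$, and so analytic determinacy, from its analytic case. Woodin proved that in $\LR$, under $\mathsf{DC}$, Turing determinacy is equivalent to $\AD$. His first proof was an early core model induction (see Cody \cite{Cod24}); a second one goes through his theorem that Turing determinacy implies the determinacy of all Suslin sets \cite{Woo21}.

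Sami \cite{Sam22} discovered that at the level $\Delta^1_1$ one can do without cones. For $\Delta^1_1$ determinacy it is enough that each cofinal $\Delta^1_1$ set of reals have two members which are $\Delta^0_\rho$-equivalent but not Turing equivalent. He calls this \emph{weak Turing determinacy}. His proof uses a $\Sigma^1_1$ set with at most one member in each hyperdegree, obtained by comparing $\omega$-models of $V=L$, and then appeals to Martin's proof of Borel determinacy.

We show that this is a general phenomenon, with no special connection to $L$. Say that $f$ is \emph{sparse} if $x_0\oplus f(x_0)\not\eqT x_1\oplus f(x_1)$ whenever $x_0\ne x_1$.

\begin{theorem*}[\ref{thm:LR}]
Assume $\ZFDC+V=\LR$. The following are equivalent.
\begin{enumerate}
\item $\AD$.
\item Every cofinal set of Turing degrees contains some degree together with its jump.
\item Every cofinal set of reals has two distinct members of the same hyperdegree.
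\item There is no sparse function.
\end{enumerate}
\end{theorem*}

\begin{theorem*}[\ref{thm:proj}]
Let $n\ge1$. $\bD{2n}$ determinacy holds if and only if there is no sparse $\bD{2n}$ function. Projective determinacy holds if and only if there is no sparse projective function.
\end{theorem*}

Turing determinacy supplies a countably complete ultrafilter on the degrees. Statement (4) only denies one instance of the Axiom of Choice. Nevertheless it has, over $\ZFDC$, the consistency strength of infinitely many Woodin cardinals (\ref{cor:strength}).

The heart of the paper is \S\ref{sec:main}. Given an undetermined game, we arrange for each real to encode a sequence of strategies, so that any two Turing equivalent reals play the game against each other. Above each $x$ we then construct a real which wins all its games. Two such reals cannot have the same degree. The difficulty is that an opponent is computed from the very real under construction. Lemma~\ref{lem:regular} meets it with a decoding under which every opponent's strategy depends continuously on one's own.

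No inner model theory is used. In \S\ref{sec:LR} we climb through $\LR$ following the pattern of Kechris and Woodin \cite{KW83}, with their transfer theorem and Steel's analysis of scales \cite{Ste83}. The form in which these are needed is set out in the Appendix. Whether Turing determinacy implies $\AD$ in $\ZFDC$ alone is not decided here; see Remark~\ref{rem:open}.

\section{Preliminaries and notation}

Our references for descriptive set theory are Moschovakis \cite{Mos09} and Kechris \cite{Kec95}.

\subsection{The ambient theory, and reals}\label{ss:reals}
We work in $\ZFDC$, which is inherited by $\LR$. The \emph{reals} are the members of $\R=2^\omega$. Finite and countable powers of $\R$ are identified with $\R$ through the joins $x\oplus y$ and $\bigoplus_kx_k$, where $(\bigoplus_kx_k)(\langle k,i\rangle)=x_k(i)$. We identify $\omega^\omega$ with a Borel subset of $\R$. The \emph{indicator} $\chi_B(x)$ is the real $111\ldots$ if $x\in B$, and $000\ldots$ otherwise.

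Fix a dense sequence $(d_j)$ in $\R$, and an enumeration $(u_n)$ of the set $2^{<\omega}$ of \emph{strings}. The word ``first'', applied to strings, refers to this enumeration. $[p]$ is the set of reals extending $p$. A set of strings is \emph{dense} if every string has an extension in it.

$\Phi_e(y)$ is the real computed from $y$ by the $e$-th oracle program, or $000\ldots$ if that program does not compute a real. Thus $\Phi_e$ is a total Borel function. Fix an enumeration $b\mapsto(e^0_b,e^1_b,k_b)$ of $\omega^3$. If $x_0\ne x_1$ and $y_0\eqT y_1$ then, after exchanging the subscripts $0$ and $1$ if necessary, there is $b$ such that
\begin{equation}\tag{$*$}
x_i(k_b)=i\quad\text{and}\quad\Phi_{e^i_b}(y_i)=y_{1-i}\qquad(i=0,1).
\end{equation}

\subsection{Games and cones}
Games have moves in $\{0,1\}$. For the pointclasses considered here, integer moves would give the same determinacy statements. $\Det(\Lambda)$ says that all games with payoff in $\Lambda$ are determined. A set of reals is \emph{cofinal} if every real is recursive in one of its members. Sets of degrees are treated as Turing closed sets of reals. By Martin's lemma, a determined cofinal set of degrees contains a \emph{cone} $\{x\mid c\leT x\}$.

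\subsection{Good pointclasses}\label{ss:good}
A \emph{scale} on $P$ is a sequence of norms $\varphi_k\colon P\to\mathrm{Ord}$ with this property: if $x_i\in P$, $x_i\to x$, and for each $k$ the sequence $\varphi_k(x_i)$ is eventually constant, with value $\lambda_k$, then $x\in P$ and $\varphi_k(x)\le\lambda_k$. Its \emph{prewellorderings} are the relations $\varphi_k(x)\le\varphi_k(y)$ on $P$. A relation $R\subseteq\R^2$ is \emph{total} if $\dom R=\R$. \emph{Uniformization} is the statement that every total relation contains the graph of a total function.

For a pointclass $\Gamma$, let $\Delta_\Gamma$ be the class of sets which are in $\Gamma$ along with their complements, and let $\Gamma^+=\exists^\R\forall^\R\Gamma$. Call $\Gamma$ \emph{good} if
\begin{itemize}
\item[--] it includes $\bS2$, and is closed under Borel preimages, countable unions, countable intersections and $\exists^\R$;
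\item[--] it has the scale property and the uniformization property.
\end{itemize}
The next statement combines the Novikov--Kond\^o theorem with Moschovakis' second periodicity and uniformization theorems \cite[\S\S4E, 6C]{Mos09}.

\begin{theorem*}
$\bS2$ is good. Suppose $\Gamma\supseteq\bS2$ is closed under Borel preimages, countable unions, finite intersections and $\exists^\R$, and has the scale property. If $\Det(\Delta_\Gamma)$ holds, then $\Gamma^+$ is good.\qed
\end{theorem*}

A \emph{$\Lambda$-function} is a function $\R\to\R$ whose graph is in $\Lambda$. For good $\Gamma$, a function $f\colon\R\to\R$ is a $\Delta_\Gamma$-function iff its graph is in $\Gamma$, iff each set $\{x\mid f(x)(k)=1\}$ is in $\Delta_\Gamma$. In particular, each total relation in $\Gamma$ is uniformized by a $\Delta_\Gamma$-function.

\section{Sparse functions}

\begin{definition}
A function $f\colon\R\to\R$ is \emph{sparse} if the reals $x\oplus f(x)$, $x\in\R$, have pairwise distinct Turing degrees. It is \emph{h-sparse} if they have pairwise distinct hyperdegrees.
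\end{definition}

\begin{definition}
A \emph{clone} is a set of functions $\R\to\R$ which contains the Borel functions, and is closed under composition and under countable joins $x\mapsto\bigoplus_kf_k(x)$.
\end{definition}

The Borel functions form a clone, and so do the $\Delta_\Gamma$-functions when $\Gamma$ is good. From $\bD2$ upward the two notions of sparseness are interchangeable.

\begin{lemma}\label{lem:hyp}
If a clone contains the $\bD2$-functions and a sparse function, it contains an h-sparse function.
\end{lemma}

\begin{proof}
We use Macintyre's inversion theorem for the hyperjump \cite[Theorem~3]{Mac77} (see also \cite{JS}), relativized to $x$: if $\mathcal O^x\leT z$, then $\mathcal O^{x\oplus w}\eqT z$ for some $w$. The relations involved are $\Delta^1_2$, so a $\bD2$-function $w(x,z)$ selects such a $w$. Given a sparse $f$, set
\[
v(x)=x\oplus\mathcal O^x,\qquad z(x)=v(x)\oplus f(v(x)),\qquad h(x)=w(x,z(x)).
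\]
Reals of the same hyperdegree have Turing equivalent hyperjumps. So $x_0\oplus h(x_0)\eqH x_1\oplus h(x_1)$ implies $z(x_0)\eqT z(x_1)$, hence $v(x_0)=v(x_1)$ and $x_0=x_1$.
\end{proof}

Here are the statements we shall prove equivalent. Item (d) is Sami's $\text{Weak-Turing-Det}_\rho(\Lambda)$.

\begin{proposition}\label{prop:list}
Let $\Lambda$ be $\Delta_\Gamma$ for a good $\Gamma$, or the class of projective sets, or the class of all sets of reals. Fix $2\le\rho<\omega_1^{\mathsf{CK}}$. Each of the following is implied by \textup{(a)} and implies \textup{(g)}.
\begin{enumerate}
\item[(a)] $\Det(\Lambda)$.
\item[(b)] Every cofinal set of degrees in $\Lambda$ contains a cone.
\item[(c)] Every cofinal set of degrees in $\Lambda$ contains some degree together with its jump.
\item[(d)] Every cofinal set in $\Lambda$ has two $\Delta^0_\rho$-equivalent members of different Turing degrees.
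\item[(e)] Every cofinal set in $\Lambda$ has two distinct members of the same Turing degree.
\item[(f)] Every cofinal set in $\Lambda$ has two distinct members of the same hyperdegree.
\item[(g)] There is no sparse $\Lambda$-function.
\end{enumerate}
\end{proposition}

\begin{proof}
The Turing closure of a set in $\Lambda$ is in $\Lambda$, and a real is $\Delta^0_2$-equivalent to its jump. So (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(f), and clearly (e)$\Rightarrow$(f).

Assume (b), and let $X\in\Lambda$ be a counterexample to (e). For each $k$, one of the two sets $\{x\in X\mid x(k)=i\}$ is cofinal, so it meets every degree in some cone. All degrees in the intersection of these cones then contain the same member of $X$, which is absurd.

Finally, the graph of an h-sparse function is a counterexample to (f). So (f)$\Rightarrow$(g), by the construction in Lemma~\ref{lem:hyp}.
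\end{proof}

\section{Sparse functions from undetermined games}\label{sec:main}

This section is devoted to the following theorem. The proof is assembled at its end.

\begin{theorem}\label{thm:main}
Let $\Lambda=\Delta_\Gamma$ where $\Gamma$ is good, or assume Uniformization and let $\Lambda$ be the class of all sets of reals. If some game in $\Lambda$ is undetermined, then there is a sparse $\Lambda$-function. Thus \textup{(a)--(g)} of \ref{prop:list} are equivalent for $\Lambda$.
\end{theorem}

\SideTitle{Names and liftings.}

\begin{definition}
A \emph{name} is a map $m\colon2^{<\omega}\to2^{<\omega}$, monotone under extension, such that $\{p\mid |m(p)|\ge k\}$ is dense for every $k$. Set
\[
G_m=\{g\in\R\mid |m(g\rs n)|\to\infty\},\qquad m[g]=\textstyle\bigcup_nm(g\rs n)\quad(g\in G_m).
\]
A name $\bar m$ is an \emph{$f$-image} of $m$ if $G_{\bar m}\subseteq G_m$ and $\bar m[g]=f(m[g])$ for all $g\in G_{\bar m}$. A \emph{lifting} of $f$ is a function $f^*\colon\R\to\R$ sending each name to an $f$-image of it. A clone is \emph{self-lifting} if it contains a lifting of each of its members.
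\end{definition}

$G_m$ is a dense $G_\delta$ set on which $g\mapsto m[g]$ is continuous. A name is regarded as a real through the characteristic function of its graph. The names then form a Borel set, on which each map $m\mapsto m(p)$ is locally constant. Operations defined on names are extended by a constant to other reals.

\subsection{Two remarks on names}\label{ss:names}
(1) \emph{If $g\mapsto f(m[g])$ is Baire measurable, then $m$ has an $f$-image.} Indeed, this function is continuous on some $G=\bigcap_kU_k\subseteq G_m$, with each $U_k$ dense open. Let $\bar m(p)$ be the longest string $s$ such that $|s|\le|p|$, $[p]\subseteq U_k$ for $k<|s|$, and $f(m[g])\in[s]$ for all $g\in[p]\cap G$.

(2) Given names $m_k$, let $m(p)$ be the longest string $s$ with $|s|\le|p|$ such that $m_k(p)(i)$ is defined and equal to $s(\langle k,i\rangle)$ whenever $\langle k,i\rangle<|s|$. We call $m$ the \emph{amalgam} of $(m_k)$. It is a name, $G_m=\bigcap_kG_{m_k}$, and $m[g]=\bigoplus_km_k[g]$. It depends continuously on the sequence $(m_k)$.

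\begin{lemma}\label{lem:generate}
If a clone $\F$ is generated by functions having liftings in $\F$, it is self-lifting. In particular, the clone of Borel functions is self-lifting.
\end{lemma}

\begin{proof}
The functions with a lifting in $\F$ are closed under composition, since $f^*\circ h^*$ lifts $f\circ h$. They are closed under countable joins, by amalgamation. It remains to lift the Borel functions.

A continuous function has the form $g\mapsto n[g]$ for a name $n$ with $G_n=\R$, and is lifted by $m\mapsto n\circ m$. A Borel function is a continuous function of a join of indicators of Borel sets. So it suffices to lift those indicators, by induction on the Borel sets. Clopen sets and complements are covered by the continuous case.

Let $B=\bigcup_kB_k$. Given $m$, put $m_k=\chi_{B_k}^*(m)$ and let $n$ be the amalgam of $(m_k)$. Give a string $p$ the value $1$ if some $m_k(p)$ begins with $1$, and the value $0$ if no extension of $p$ has the value $1$. Values pass to extensions, and the strings with a value are dense. Let $\bar m(p)$ be the value of $p$ repeated $|n(p)|$ times, or the empty string if $p$ has no value. Then $\bar m$ is a $\chi_B$-image of $m$, and is a Borel function of $(m_k)$.
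\end{proof}

Next comes the coding device of Friedberg's jump inversion theorem \cite{Frd57}. What matters for us is that decoding is defined and continuous on \emph{all} reals.

\begin{lemma}\label{lem:code}
There are continuous functions $\Enc$ and $\Dec$, defined on all pairs consisting of a name and a real, such that $\Enc(m,z)\in G_m$ and $\Dec(m,\Enc(m,z))=z$.
\end{lemma}

\begin{proof}
Let $E(m,p,k)$ be the first extension $q$ of $p$ with $|m(q)|\ge k$. It is locally constant in $m$. Set $\Enc(m,z)=\bigcup_kp_k$, where $p_0$ is empty and $p_{k+1}=E(m,p_k,k)\cat z(k)$. Given any real $g$, let $q_0$ be empty, $\ell_k=|E(m,q_k,k)|$ and $q_{k+1}=g\rs(\ell_k+1)$. Set $\Dec(m,g)(k)=g(\ell_k)$. If $g=\Enc(m,z)$, then $q_k=p_k$ and $g(\ell_k)=z(k)$ for all $k$.
\end{proof}

\SideTitle{Charts.}

\begin{definition}
A \emph{chart} in a clone $\F$ is a triple $(\pi,\kappa,\delta)$ of members of $\F$ such that, for all $s,z\in\R$,
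\[
\kappa(\pi(s,z))=s\quad\text{and}\quad\delta(\pi(s,z))=z.
\]
Its \emph{fiber} over $s$ is $\{\pi(s,z)\mid z\in\R\}$. The chart is \emph{regular} if, for all $s$ and $e$, the maps
\[
z\mapsto\pi(s,z)\quad\text{and}\quad z\mapsto\delta(\Phi_e(\pi(s,z)))
\]
are continuous on $\R$.
\end{definition}

No continuity in $s$ is required. In the second map, $\delta$ is applied to a real which need not lie in the same fiber, or in any fiber.

\begin{lemma}\label{lem:regular}
Let $\F$ be self-lifting. For every chart in $\F$ there is a regular chart in $\F$ whose fiber over each $s$ is contained in the original fiber over $s$.
\end{lemma}

\begin{proof}
Let $m_s$ be the obvious name for $g\mapsto s\oplus g$. For $F\in\F$, the function $s\mapsto F^*(m_s)$ is in $\F$, its values are names, and $F(s,\cdot)$ is continuous on $G_{F^*(m_s)}$. Given the chart $(\pi,\kappa,\delta)$, define $F_k,N_k\in\F$ recursively:
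\begin{align*}
F_0(s,g)&=\pi(s,g)\oplus\textstyle\bigoplus_e\delta(\Phi_e(\pi(s,g))),\\
N_k(s)&=F_k^*(m_s),\\
F_{k+1}(s,g)&=\textstyle\bigoplus_eN_k\bigl(\kappa(\Phi_e(\pi(s,g)))\bigr).
\end{align*}
Let $N(s)$ be the amalgam of $(N_k(s))_k$, so that $N\in\F$. Every $F_k(s,\cdot)$ is continuous on $G_{N(s)}$. Since amalgamation is continuous, so are the three maps
\begin{equation}\label{eq:three}
g\mapsto\pi(s,g),\qquad g\mapsto\delta(\Phi_e(\pi(s,g))),\qquad g\mapsto N\bigl(\kappa(\Phi_e(\pi(s,g)))\bigr)
\end{equation}
on $G_{N(s)}$, for each $e$. Now set
\[
\bar\pi(s,z)=\pi\bigl(s,\Enc(N(s),z)\bigr),\qquad\bar\delta(y)=\Dec\bigl(N(\kappa(y)),\delta(y)\bigr).
\]
By Lemma~\ref{lem:code}, $(\bar\pi,\kappa,\bar\delta)$ is a chart, and its fibers lie in the old ones. For fixed $s$, the real $g=\Enc(N(s),z)$ is in $G_{N(s)}$ and depends continuously on $z$. The first map in \eqref{eq:three} takes it to $\bar\pi(s,z)$. Applying $\Dec$ to the values of the third and second maps gives $\bar\delta(\Phi_e(\bar\pi(s,z)))$. Hence the new chart is regular.
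\end{proof}

\subsection{Nested fibers}\label{ss:nested}
Suppose $K_n=\{\pi_n(s_n,z)\mid z\in\R\}$ are fibers of regular charts, and $K_0\supseteq K_1\supseteq\cdots$. They are compact and nonempty, hence so is $\bigcap_nK_n$. This intersection meets $[p]$ iff $\forall n\,\exists j\;\pi_n(s_n,d_j)\in[p]$. Its leftmost point is therefore a Borel function of the array $(\pi_n(s_n,d_j))_{n,j}$.

\SideTitle{Playing against every opponent.}

Read a real $\sigma$ as the strategy, for either player, which plays $\sigma(n)$ at the position $u_n$. Let $\sigma*\tau$ be the play in which Player~I follows $\sigma$ and Player~II follows $\tau$. For $A\subseteq\R$, set
\[
W_0=\{(\sigma,\tau)\mid\sigma*\tau\in A\},\qquad W_1=\{(\sigma,\tau)\mid\tau*\sigma\notin A\}.
\]
Thus $(\sigma,\tau)\in W_0$ iff $(\tau,\sigma)\notin W_1$.

\begin{lemma}\label{lem:reply}
Let $A$ be undetermined, $i<2$, and $\Psi\colon\R\to\R$ continuous. Then $(\sigma,\Psi(\sigma))\in W_i$ for some $\sigma$.
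\end{lemma}

\begin{proof}
Suppose this fails for $i=0$. Then $K=\{\sigma*\Psi(\sigma)\mid\sigma\in\R\}$ is compact and disjoint from $A$. No strategy of Player~I avoids $K$. By the Gale--Stewart theorem, Player~II has a strategy all of whose plays are in $K$, and this strategy wins the game $A$. The case $i=1$ is symmetric.
\end{proof}

The \emph{code} of a continuous $\Psi$ is $c=\bigoplus_j\Psi(d_j)$, and we then write $\Psi=\Psi_c$. The set of codes is Borel, by uniform continuity, and so is the map $(c,\sigma)\mapsto\Psi_c(\sigma)$. The \emph{reply relations} of $A$ are
\[
R_i=\{(c,\sigma)\mid c\text{ is not a code, or }(\sigma,\Psi_c(\sigma))\in W_i\}\qquad(i=0,1).
\]
They are total when $A$ is undetermined.

\begin{proposition}\label{prop:game}
If a self-lifting clone $\F$ contains functions $H_0,H_1$ such that $(c,H_i(c))\in R_i$ for all $c$ and $i$, then $\F$ contains a sparse function.
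\end{proposition}

\begin{proof}
We construct regular charts $(\pi_b,\kappa_b,\delta_b)$ in $\F$, for $b<\omega$, with fibers $K_b(x)\supseteq K_{b+1}(x)$. Write $\delta_b(y)=S_b(y)\oplus T_b(y)$; we think of $S_b(y)$ as the $b$-th strategy of $y$. We shall ensure:
\begin{equation}\label{eq:win}
\text{if }y\in K_{b+1}(x)\text{ and }i=x(k_b),\text{ then }\bigl(S_b(y),\,S_b(\Phi_{e^i_b}(y))\bigr)\in W_i.
\end{equation}

For $b=0$, apply Lemma~\ref{lem:regular} to the chart $(x,z)\mapsto x\oplus z$. Suppose the $b$-th chart is given. For $x,z\in\R$ and $i=x(k_b)$, the map
\[
\sigma\mapsto S_b\bigl(\Phi_{e^i_b}(\pi_b(x,\sigma\oplus z))\bigr)
\]
is continuous, by regularity. Its code $c(x,z)$ is the join of its values at the $d_j$, so the function $c$ is in $\F$. Put
\[
\pi(x,z)=\pi_b\bigl(x,\;H_{x(k_b)}(c(x,z))\oplus z\bigr).
\]
Then $(\pi,\kappa_b,T_b)$ is a chart in $\F$. Its fiber over $x$ is contained in $K_b(x)$, and each point of that fiber satisfies the conclusion of \eqref{eq:win}. Apply Lemma~\ref{lem:regular} to it to get the next chart.

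Let $Y(x)$ be the leftmost point of $\bigcap_bK_b(x)$. By \ref{ss:nested}, $Y\in\F$. Since $Y(x)\in K_0(x)$, we have $Y(x)=x\oplus f(x)$ for some $f\in\F$.

Suppose that $x_0\ne x_1$ and that the reals $y_i=Y(x_i)$ are Turing equivalent. Take $b$ as in $(*)$ of \ref{ss:reals}. Two applications of \eqref{eq:win} give $(S_b(y_0),S_b(y_1))\in W_0$ and $(S_b(y_1),S_b(y_0))\in W_1$, a contradiction. So $f$ is sparse.
\end{proof}

\SideTitle{The Baire property.}

Liftings require Baire measurability, which is not among our hypotheses. We show that its failure also produces a sparse function. For this Borel charts suffice, each carrying a single integer.

\begin{lemma}\label{lem:lip}
There are Borel functions $y\colon\R\times\omega^\omega\to\R$ and $t\colon\R\to\omega^\omega$ such that:
\begin{enumerate}
\item $y(x,a)$ has the form $x\oplus z$, and $t(y(x,a))=a$;
\item for each $e\le n$, the integer $t(\Phi_e(y(x,a)))(n)$ depends only on $x$ and $a\rs(n+1)$.
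\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell(z)$ be the place of the first $1$ in $z$, or $0$ if there is none. The level sets of $\ell$ are closed. We construct regular Borel charts $(\pi_n,\kappa_n,\delta_n)$ with fibers $K_n(s)$, where $s$ ranges over $\R\times\omega^n$, identified with $\R$ by a Borel bijection. We set $t(y)(n)=\ell(\delta_n(y))$.

Start as before from $(x,z)\mapsto x\oplus z$, using Lemmas \ref{lem:generate} and~\ref{lem:regular}. Suppose the $n$-th chart is given. For $s\in\R\times\omega^n$, the finitely many maps
\[
z\mapsto\ell\bigl(\delta_n(\Phi_e(\pi_n(s,z)))\bigr)\qquad(e\le n)
\]
have closed level sets. By the Baire category theorem, for each $j<\omega$ there is a string $p$ extending $0^j1$ such that all these maps are constant on $[p]$. Let $p(s,j)$ be the first one. Constancy can be tested on the points of our dense sequence, so $p(s,j)$ is a Borel function of $s$. The map
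\[
((s,j),z)\mapsto\pi_n(s,\,p(s,j)\cat z)
\]
gives a Borel chart, since $s$, $j$ and $z$ can be recovered in turn using $\kappa_n$ and $\delta_n$. Apply Lemma~\ref{lem:regular} to it to get the next chart.

For $y\in K_{n+1}(s,j)$ we have $t(y)(n)=j$, and $t(\Phi_e(y))(n)$ depends only on $(s,j)$ when $e\le n$. Let $y(x,a)$ be the leftmost point of $\bigcap_nK_n(x,a\rs n)$. This is a Borel function by \ref{ss:nested}.
\end{proof}

\begin{proposition}\label{prop:BP}
Let $\Lambda$ be as in Theorem~\ref{thm:main}. If some set in $\Lambda$ lacks the Baire property, there is a sparse $\Lambda$-function.
\end{proposition}

\begin{proof}
By passing to a basic neighborhood, we get $B\in\Lambda$ such that $B$ and its complement are both nonmeager in every nonempty open set. We let reals play Banach--Mazur games for $B$, one game for each $b<\omega$.

Let each integer $j$ code a sequence $(j)_0,(j)_1,\ldots$ of nonempty strings, so that every finite sequence of nonempty strings begins some coded sequence. Say that round $n$ \emph{counts} for $b$ if $n\ge e^0_b,e^1_b$ and $|u_n|>k_b$. All but finitely many rounds count for $b$. For $a^0,a^1\in\omega^\omega$, let $o_b(a^0,a^1)\in\R$ be the concatenation, over the rounds $n$ counting for $b$ in increasing order, of the strings
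\[
(a^i(n))_b,\quad\text{where }i=u_n(k_b).
\]
With $y$ and $t$ from Lemma~\ref{lem:lip}, define the Borel function $O_b(x,a)=o_b(a^0,a^1)$, where for $i=x(k_b)$ we take
\[
a^i=a,\qquad a^{1-i}=t\bigl(\Phi_{e^i_b}(y(x,a))\bigr).
\]

\smallskip\noindent\textsc{Claim.} For each $x$ there is $a$ such that, for all $b$: $O_b(x,a)\in B\Leftrightarrow x(k_b)=0$.

\smallskip
Fix $x$. Let $B_b$ be $B$ if $x(k_b)=0$, and its complement otherwise. By \ref{lem:lip}(2), the part of $O_b(x,a)$ contributed by the rounds below $n$ depends only on $v=a\rs n$. Call it $w_b(v)$, and set
\[
Q_N(v)=\textstyle\prod_{b<N}[w_b(v)]\subseteq\R^N.
\]
Call $v\in\omega^n$ \emph{$N$-free} if $u_n$ is an initial segment of $x$ and round $n$ counts for all $b<N$. Every finite sequence has $N$-free proper extensions. If $v$ is $N$-free then $w_b(v\cat j)=w_b(v)\cat(j)_b$ for all $b<N$, so every nonempty open subset of $Q_N(v)$ contains some $Q_N(v\cat j)$. Hence
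\[
D_{N,v}=\bigl(\R^N\setminus Q_N(v)\bigr)\;\cup\;\bigcup\{Q_N(\bar v)\mid\bar v\supsetneq v\text{ is $(N{+}1)$-free}\}
\]
is dense and open in $\R^N$.

Call a tuple $\vec z\in\R^M$ \emph{generic} if, for all $N\ge M$ and all $N$-free $v$, the section of $D_{N,v}$ at $\vec z$ is dense in $\R^{N-M}$. For $N=M$ this means $\vec z\in D_{N,v}$. The empty tuple is generic. By the Kuratowski--Ulam theorem, if $\vec z$ is generic then so is $(\vec z,z)$ for comeager many $z$.

We now choose $N$-free sequences $v_N$ and reals $z_b\in B_b$, such that $(z_0,\ldots,z_{N-1})$ is generic and lies in $Q_N(v_N)$. Let $v_0$ be any $0$-free sequence. At stage $N$ the tuple is in $D_{N,v_N}$, so it lies in $Q_N(v_{N+1})$ for some $(N{+}1)$-free $v_{N+1}\supsetneq v_N$. The set $B_N\cap[w_N(v_{N+1})]$ is nonmeager, so it has a member $z_N$ which keeps the tuple generic. Finally let $a=\bigcup_Nv_N$. Then $O_b(x,a)=z_b$ for all $b$, which proves the Claim.

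\smallskip
The relation in the Claim is in $\Lambda$. Uniformize it by a $\Lambda$-function $x\mapsto a(x)$, and write $y(x,a(x))=x\oplus f(x)$. Suppose that $x_0\ne x_1$ and that the reals $y_i=y(x_i,a(x_i))$ are Turing equivalent. Take $b$ as in $(*)$. Since $t(y_i)=a(x_i)$,
\[
O_b(x_0,a(x_0))=o_b(a(x_0),a(x_1))=O_b(x_1,a(x_1)).
\]
The left side is in $B$ and the right side is not. So $f$ is sparse.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $\Lambda$ be as in Theorem~\ref{thm:main}. If every set in $\Lambda$ has the Baire property, the clone of $\Lambda$-functions is self-lifting.
\end{proposition}

\begin{proof}
Under Uniformization this follows at once from \ref{ss:names}(1). Let then $\Lambda=\Delta_\Gamma$ with $\Gamma$ good. We use the familiar fact that the norms of a scale are locally constant on a comeager set.

By Lemma~\ref{lem:generate} it suffices to lift $\chi_B$ for $B\in\Lambda$. Fix $\Gamma$-scales on $B$ and on its complement. Write $x\sim_ky$ if $\chi_B(x)=\chi_B(y)$ and the norms of index $\le k$ of the relevant scale agree at $x$ and $y$. This is the equivalence relation of a prewellordering of $\R$ which belongs to $\Lambda$.

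A \emph{witness} for a name $m$ is a sequence $(g_j)$ of members of $G_m$, dense in $\R$, such that for each $k$ the set
\[
D_k=\{p\mid |m(p)|\ge k,\text{ and }m[g_i]\sim_km[g_j]\text{ for all }g_i,g_j\in[p]\}
\]
is dense. Every name has a witness. Indeed, a wellordered union of meager sets is meager if the associated prewellordering has the Baire property \cite[8.49]{Kec95}. So for each $k$ there is a dense set of strings $p$ such that $m[g]$ lies in a single $\sim_k$-class for all $g\in[p]$ outside a meager set. Remove these countably many meager sets from $G_m$, and take a dense sequence in what remains.

The relation ``$(g_j)$ is a witness for $m$'' is in $\Lambda$, so a $\Lambda$-function selects a witness for each name. It is now enough to obtain a $\chi_B$-image of $m$ as a Borel function of $m$ and a witness.

The sets $D_k$ decrease, and are closed under extension. For $p\in D_0$, let $\varepsilon(p)$ be $1$ if $m[g_j]\in B$ for the $g_j$ in $[p]$, and $0$ otherwise. Let $\bar m(p)$ be $\varepsilon(p)$ repeated $k$ times, where $k\le|p|$ is largest with $p\in D_k$. For $p\notin D_0$ let $\bar m(p)$ be empty. Then $\bar m$ is a name.

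If $g\in G_{\bar m}$, then $g$ has an initial segment in each $D_k$, so $g\in G_m$. Choose $g_{j_n}\in[g\rs n]$. The reals $m[g_{j_n}]$ converge to $m[g]$, and for each $k$ they eventually lie in one $\sim_k$-class. By the definition of a scale, $\chi_B(m[g])$ is the eventual value of $\chi_B(m[g_{j_n}])$, and this is $\bar m[g]$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $A\in\Lambda$ be undetermined. By Proposition~\ref{prop:BP} we may assume that all sets in $\Lambda$ have the Baire property. Then the clone of $\Lambda$-functions is self-lifting, by Proposition~\ref{prop:lift}. The reply relations of $A$ are in $\Lambda$, and are total by Lemma~\ref{lem:reply}, so they are uniformized by $\Lambda$-functions. Proposition~\ref{prop:game} gives a sparse $\Lambda$-function.
\end{proof}

\section{Projective determinacy and determinacy in $\LR$}\label{sec:LR}

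Determinacy at one level yields scales at the next, so Theorem~\ref{thm:main} can be iterated.

\begin{theorem}\label{thm:proj}
Statements \textup{(a)--(g)} of \ref{prop:list} are equivalent for $\Lambda=\bD{2n}$, for each $n\ge1$. They are also equivalent for the class of projective sets.
\end{theorem}

\begin{proof}
The proof of \ref{prop:list} uses only closure properties, which $\bD{2n}$ has. So it remains to show (g)$\Rightarrow$(a). Assume there is no sparse $\bD{2n}$-function. The class $\bS2$ is good. If $k\le n$ and $\bS{2k}$ is good, then $\Det(\bD{2k})$ holds by Theorem~\ref{thm:main}, and $\bS{2k+2}$ is good by \ref{ss:good}. By induction, $\Det(\bD{2n})$ holds. The projective case follows.
\end{proof}

\begin{theorem}\label{thm:LR}
Assume $V=\LR$. Statements \textup{(a)--(g)} of \ref{prop:list} are equivalent for the class of all sets of reals. In particular, $\AD$ holds if and only if there is no sparse function.
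\end{theorem}

We index the Jensen hierarchy so that $\J1=V_{\omega+1}$. The sets of reals in $\J2$ are then the projective sets. We need a description of the first level at which determinacy fails. It is extracted in the Appendix from the work of Steel and of Kechris and Woodin.

\begin{proposition}\label{prop:first}
Assume $V=\LR$. Let $\alpha\ge2$, and let $\Lambda$ be the class of sets of reals in $\J\alpha$. Suppose that $\Det(\Lambda)$ holds and that $\J{\alpha+1}$ contains an undetermined set. Then there is a pointclass $\Gamma$ such that each set of reals in $\J{\alpha+1}$ belongs to one of $\Gamma^+,\Gamma^{++},\ldots$, and either
\begin{enumerate}
\item[(I)] $\Gamma$ is good, or
\item[(II)] $\Gamma$ is the class of countable unions of sets in $\Lambda$, and every set in $\Lambda$ has a scale each of whose prewellorderings is in $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:LR}}]
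Suppose there is no sparse function, and $\AD$ fails. Let $\alpha$ be least such that $\J{\alpha+1}$ contains an undetermined set. By Theorem~\ref{thm:proj}, $\alpha\ge2$. Take $\Lambda$ and $\Gamma$ as in Proposition~\ref{prop:first}.

It suffices to show that $\Gamma^+$ is good. For then, applying Theorem~\ref{thm:main} and \ref{ss:good} alternately, each of the increasing classes $\Gamma^+,\Gamma^{++},\ldots$ is good, and the sets which lie in it along with their complements are determined. This covers every set of reals in $\J{\alpha+1}$, a contradiction.

In case (I), $\Gamma^+$ is good by the same two results. Consider case (II). The class $\Lambda$ includes the projective sets, and is closed under Boolean operations, real quantifiers and Borel preimages. So $\Gamma$ has the closure properties required in the theorem of \ref{ss:good}. It also has the scale property: write $P\in\Gamma$ as a disjoint union of sets $P_n\in\Lambda$ with scales $(\varphi^n_k)_k$ as in (II), and give $x\in P_n$ the norms $(n,\varphi^n_k(x))$, ordered lexicographically. It remains to prove $\Det(\Delta_\Gamma)$. Let $\F$ be the clone generated by the indicators of sets in $\Lambda$.

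\smallskip\noindent\textsc{Claim.} Every total relation in $\Gamma$ is uniformized by a function in $\F$.

\smallskip
First let $R\in\Lambda$ be any relation, with a scale $(\varphi_k)$ as in (II). Put $R^0=R$. Let $R^{k+1}$ consist of those $(x,y)\in R^k$ for which $(y(k),\varphi_k(x,y))$ is lexicographically least, among pairs in $R^k$ with first coordinate $x$. Each $R^k$ is in $\Lambda$. Define
\[
f_R(x)(k)=1\iff\exists y\,\bigl((x,y)\in R^{k+1}\text{ and }y(k)=1\bigr).
\]
Then $f_R\in\F$. For $x\in\dom R$, choose $y_k$ with $(x,y_k)\in R^{k+1}$. These reals converge to $f_R(x)$, and each norm is eventually constant along $(x,y_k)$. Hence $(x,f_R(x))\in R$. For a total relation $\bigcup_nP_n$ with $P_n\in\Lambda$, use $f_{P_n}(x)$ for the least $n$ with $x\in\dom P_n$. This function is in $\F$ too, which proves the Claim.

\smallskip
Let $B\in\Lambda$. By $\Det(\Lambda)$, all sets in $\Lambda$ have the Baire property. So the relation ``$m$ is not a name, or $\bar m$ is a $\chi_B$-image of $m$'' is total, by \ref{ss:names}(1). It is in $\Lambda$, so the Claim gives a lifting of $\chi_B$ in $\F$. By Lemma~\ref{lem:generate}, $\F$ is self-lifting.

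If $A\in\Delta_\Gamma$ were undetermined, its two reply relations would be total and in $\Gamma$. The Claim and Proposition~\ref{prop:game} would then give a sparse function. So $\Det(\Delta_\Gamma)$ holds.
\end{proof}

Thus in $\LR$ the cone filter is either an ultrafilter or very far from one.

\begin{corollary}
Assume $V=\LR$. If $\AD$ fails, there is a family $(X_r)_{r\in\R}$ of pairwise disjoint cofinal sets, each closed under $\eqH$. In particular, $\AD$ holds if every set of hyperdegrees contains or omits a cone.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:LR} and Lemma~\ref{lem:hyp} there is an h-sparse function $h$. Let $X_r$ be the closure under $\eqH$ of $\{(r\oplus x)\oplus h(r\oplus x)\mid x\in\R\}$.
\end{proof}

\begin{corollary}\label{cor:strength}
In $\ZFDC$, each of \textup{(b)--(g)} of \ref{prop:list}, asserted for all sets of reals, implies that $\AD$ holds in $\LR$. Over $\ZFDC$, each is equiconsistent with $\mathsf{ZFC}$ plus the existence of infinitely many Woodin cardinals.
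\end{corollary}

\begin{proof}
Each implies (g), which passes to $\LR$. For the second assertion, use Woodin's theorem that $\ZFDC+\AD$ is equiconsistent with that large cardinal theory (see \cite{KoW10}).
\end{proof}

\begin{remark}\label{rem:open}
Uniformization enters our argument in selecting replies and liftings for all $x$ at once. We do not know how to avoid it, and so we do not know whether $\ZFDC$ alone proves that an undetermined game yields a sparse function. A positive answer would settle the conjecture that Turing determinacy implies $\AD$. Nor do we know whether (g) can replace Turing determinacy in Woodin's theorem on arbitrary Suslin sets. The odd projective levels are not treated here, and Theorem~\ref{thm:proj} does not subsume the results of Sami and Harrington on $\Delta^1_1$ and $\Sigma^1_1$ sets.
\end{remark}

\section{Appendix}

We derive Proposition~\ref{prop:first} from known results. Definitions over $\J\alpha$ may always use the parameter $V_{\omega+1}$.

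A \emph{gap} is a maximal interval $[\beta,\alpha]$ such that $\J\beta$ and $\J\alpha$ satisfy the same $\Sigma_1$ statements about reals. If $\J\beta$ is not admissible, then $\beta=\alpha$. The remaining gaps are divided into \emph{weak} and \emph{strong} ones by a reflection property, whose definition we shall not need; see \cite{Ste83} or \cite[\S1.1]{SS}. We use the following facts.
\begin{enumerate}
\item[(S1)] If $\gamma>1$ and all games in $\J\gamma$ are determined then, for each real $z$, the class of sets $\Sigma_1$-definable over $\J\gamma$ from $z$ has the scale property.
\item[(S2)] If $\alpha>1$ begins a gap and $\J\alpha$ is not admissible, then each set of reals in $\J{\alpha+1}$ is obtained by finitely many real quantifiers from a set which is $\Sigma_1$-definable over $\J\alpha$ from a real.
\item[(S3)] Suppose all games in $\J\alpha$ are determined, and $\alpha>1$ begins a gap or ends a weak gap. Then each set of reals in $\J\alpha$ has a scale each of whose prewellorderings is in $\J\alpha$. If $\alpha$ ends a weak gap, each set of reals in $\J{\alpha+1}$ is obtained by finitely many real quantifiers from a countable union of sets in $\J\alpha$.
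\item[(KW)] If $\alpha$ ends a strong gap and all games in $\J\alpha$ are determined, then all games in $\J{\alpha+1}$ are determined.
\end{enumerate}
(S1)--(S3) are from Steel's analysis \cite[\S\S2--3]{Ste83}, which builds on work of Martin and Moschovakis; the scales in (S3) are those constructed for Theorems 2.1 and 3.7 there. (KW) is the transfer theorem of Kechris and Woodin \cite{KW83}. See also \cite[\S1]{Ste05}, where these facts organize the core model induction.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:first}}]
The $\Sigma_1$ statement ``there is an undetermined set'' holds in $\J{\alpha+1}$ and fails in $\J\alpha$. So $\alpha$ ends a gap. By (KW) this gap is not strong. If it is weak, (S3) gives alternative (II).

Otherwise $\alpha$ begins its gap and $\J\alpha$ is not admissible. Let $\Sigma$ be the class of sets of reals which are $\Sigma_1$-definable over $\J\alpha$ from a real. If $\alpha$ is a successor or has cofinality $\omega$, then $\J\alpha$ is the union of an increasing $\omega$-sequence of transitive sets belonging to it. Each set in $\Sigma$ is then a countable union of sets in $\Lambda$, and (S2) and (S3) give alternative (II).

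Finally let $\alpha$ have uncountable cofinality, and take $\Gamma=\Sigma$. By (S2) we need only check that it is good. It includes the projective sets, and is closed under Borel preimages and $\exists^\R$. Using a universal $\Sigma_1$ formula, it is closed under countable unions. It is closed under countable intersections as well, since countably many witnesses always lie in one $\J\gamma$ with $\gamma<\alpha$. It has the scale property by (S1).

For uniformization, let $R$ be defined by a $\Sigma_1$ formula from $z$. For $1<\gamma<\alpha$ let $R_\gamma$ be the relation defined by the same formula over $\J\gamma$, so that $R=\bigcup_\gamma R_\gamma$. By (S1), $R_\gamma$ has a uniformization which is first-order definable over $\J\gamma$ from $z$. Let $f_\gamma$ be the one whose defining formula comes first. Put $f(x)=f_\gamma(x)$ for the least $\gamma$ with $x\in\dom R_\gamma$. The satisfaction relations of the $\J\gamma$, $\gamma<\alpha$, are uniformly $\Sigma_1$ over $\J\alpha$. So the graph of $f$ is in $\Gamma$, and alternative (I) holds.
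\end{proof}

\end{document}
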